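# Stein fillings of unit cotangent bundles of hyperbolic surfaces are standard

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a closed surface with $\chi(\Sigma)<0$. We prove that every Stein filling of its unit cotangent bundle is diffeomorphic, and in fact Stein deformation equivalent, to the disk cotangent bundle. This settles the Stein case of the conjecture of Wendl recorded by Li, Mak and Yasui.

## 1. Introduction

Let $\Sigma$ be a closed connected surface. Its unit cotangent bundle $Y=S^*\Sigma$, with the canonical contact structure $\xi$, is Stein filled by the disk bundle $D^*\Sigma$. This filling is unique for the sphere (McDuff [Mc], Hind [Hi]) and for the torus (Wendl [W1]).

Li, Mak and Yasui [LMY] record the following conjecture, which they heard from Wendl: for orientable $\Sigma$ of any genus, every Stein or exact filling of $(Y,\xi)$ is diffeomorphic to $D^*\Sigma$. The best previous results for $\chi(\Sigma)<0$ are these.

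* For orientable $\Sigma$, every exact filling has the integral homology and intersection form of $D^*\Sigma$ [LMY].
* Every Stein filling is topologically s-cobordant to $D^*\Sigma$ rel boundary. This is due to Sivek and Van Horn-Morris [SV] for orientable $\Sigma$, and to Y. Li and Ozbagci [LO] for nonorientable $\Sigma$. It does not determine even the homeomorphism type, since the topological s-cobordism theorem is not available for these fundamental groups.
* For orientable $\Sigma$, minimal strong fillings are far from unique [LMY, GZ].

We determine the Stein fillings completely.

**Theorem A.** *Let $\Sigma$ be a closed connected surface with $\chi(\Sigma)<0$, orientable or not, and let $W$ be a Stein filling of $(S^*\Sigma,\xi)$. Then:*

1. *the contactomorphism $\partial W\to S^*\Sigma$ extends to a diffeomorphism $W\to D^*\Sigma$;*
2. *the completion of $W$ is exact symplectomorphic to $T^*\Sigma$;*
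3. *$W$ is Stein deformation equivalent to $D^*\Sigma$.*

By [CE], the corresponding statement for Weinstein fillings follows.

**Corollary B.** *If $\Sigma$ is nonorientable and $\chi(\Sigma)<0$, then every minimal weak symplectic filling of $(S^*\Sigma,\xi)$ is symplectic deformation equivalent, and in particular diffeomorphic, to $D^*\Sigma$.*

For orientable $\Sigma$, we do not settle the conjecture for exact fillings that are not Weinstein.

**Method.** For orientable $\Sigma$ of genus at least two we have $b_2^+(D^*\Sigma)=1$. So no symplectic cap turns the filling into a rational or ruled surface, and the usual source of holomorphic spheres is missing.

We therefore pass to the universal cover. The cotangent bundle of the hyperbolic plane is a bidisc in $\mathbb P^1\times\mathbb P^1$. We remove an infinite tube around its zero section and glue in the universal cover of $W$. Two observations make the resulting noncompact manifold usable.

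* The Stein condition allows the Fubini–Study form to be extended over the cover, so that it tames an almost complex structure invariant under the deck group (§3).
* The form itself is not invariant, so each of its translates gives a separate area bound. Together with the Schwarz lemma, these bounds prevent a pencil of spheres from escaping to infinity (§4).

The pencil must have a reducible member. Its components generate two transverse rulings, and Gromov's argument for $S^2\times S^2$ [Gr] can then be carried out equivariantly (§5). The pencil also produces the plurisubharmonic functions needed for the Stein homotopy (§6).

We assume that $\Sigma$ is orientable until §7.

## 2. Conventions and quoted results

Contact structures are cooriented. On an almost complex manifold put
$$d^cu=-du\circ J,\qquad \mathcal L_u(v)=dd^cu(v,Jv),\qquad |\partial u(v)|^2=du(v)^2+du(Jv)^2 .$$
Then $\mathcal L_{\chi(u)}=\chi'\mathcal L_u+\chi''|\partial u|^2$. We call $u$ *strictly plurisubharmonic* (spsh) if $\mathcal L_u(v)>0$ for all $v\ne0$.

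If $u$ is spsh, then $d^cu$ is a Liouville form. Its Liouville field $v$ satisfies $du(v)=\mathcal L_u(v)$, so it is gradient-like for $u$. Hence a path $(J_s,u_s)$ on a compact domain, with $u_s$ spsh and the boundary a regular maximal level, gives a Weinstein homotopy after a small perturbation of the functions.

We use the following results.

**(F1)** [SV, Theorem 1.1], [LO, Theorem 1.1]. A Stein filling $W$ as in Theorem A is homotopy equivalent to $\Sigma$.

Since $W$ is Stein, $\pi_1Y\to\pi_1W$ is onto. The image of the fibre subgroup is a normal cyclic subgroup of a hyperbolic surface group, so it is trivial. Surface groups are Hopfian, so the induced map $\pi_1\Sigma\to\pi_1W$ is an isomorphism.

**(F2)** [Gr, MS, W2]. We use positivity of intersections, the adjunction formula, the monotonicity lemma, and Gromov compactness for curves in a fixed compact set. Also, in any almost complex 4-manifold, an embedded holomorphic sphere of square zero has a neighbourhood which is smoothly and trivially fibred by holomorphic spheres, with the given sphere as a fibre.

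**(F3)** Bishop's theorem [Ch, §§15–16]. A sequence of closed analytic curves of bounded area in a complex manifold has a subsequence converging locally in the Hausdorff sense to an analytic curve. The subsequence also converges as currents, to the same curve with positive integer multiplicities.

**(F4)** [AB, ES]. Smooth Beltrami coefficients on the disc with $|\mu|\le k<1$ have normalized quasiconformal solutions which are diffeomorphisms of the disc. If the coefficients converge in $C^\infty_{\rm loc}$, the solutions converge in $C^\infty_{\rm loc}$ and uniformly on the closed disc.

The Douady–Earle extension [DE] assigns to each orientation-preserving homeomorphism $h$ of the circle a diffeomorphism $\operatorname{ex}(h)$ of the disc, with $\operatorname{ex}(\mathrm{id})=\mathrm{id}$. It commutes with composition on either side by automorphisms of the disc. It is continuous from the uniform topology to $C^\infty_{\rm loc}$.

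**(F5)** [CE, Theorem 1.1 and Chapter 15]. Two Stein domain structures whose Weinstein structures are homotopic are Stein homotopic.

## 3. The model and a taming form on the cover

### The bidisc

Let $\mathbb D$ be the unit disc with its metric of curvature $-1$ and area form $\sigma$. Write $\Sigma=\mathbb D/\Gamma$ with $\Gamma\subset G=\operatorname{Aut}(\mathbb D)$.

Let $Q=\mathbb P^1\times\mathbb P^1$, with complex structure $J_0$. The group $G$ acts on $Q$ by
$$g(z,w)=(g(z),\bar g(w)),\qquad \bar g(w)=\overline{g(\bar w)}.$$
On $\mathbb D^2$ consider the invariant function
$$\varphi=\log\frac{|1-zw|^2}{(1-|z|^2)(1-|w|^2)}=2\log\cosh t,\qquad t=\tfrac12\operatorname{dist}(z,\bar w).$$
Put $\lambda_0=d^c\varphi$. Then $\omega_0=d\lambda_0=\sigma_z+\sigma_w$. Norms on $\mathbb D^2$ refer to the product hyperbolic metric. The gradient and Hessian of $\varphi$ are bounded.

Identify $T\mathbb D$ with $\mathbb D^2$ equivariantly by
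$$(p,v)\longmapsto (z,\bar w)=(\exp_p(-iv),\exp_p(iv)).$$
Thus $p$ is the midpoint of $z$ and $\bar w$, and $t=|v|$.

By the first variation formula, $d^c(2t)$ evaluated on a variation is the sum of the normal components, in the direction of $v$, of the corresponding Jacobi field at the two ends of the segment $[\bar w,z]$. This sum is $2\cosh t$ times the normal component at $p$. Hence
$$\lambda_0=\frac{2\sinh t}{t}\,\langle v,dp\rangle .$$
So $V=\mathbb D^2/\Gamma$, with the form $\lambda_0$, is isomorphic to $(T^*\Sigma,\lambda_{\rm can})$. The sublevel sets of $\varphi$ give the standard Stein structure on $D^*\Sigma$. This is the well-known Grauert tube model; compare [DO].

The Fubini–Study form of area $1$ on $\mathbb P^1$ restricts to $m\sigma$ on $\mathbb D$, where
$$m(z)=\frac1{4\pi\cosh^2\operatorname{dist}(0,z)},\qquad |d\log m|\le2 .$$
Let $\Omega_0$ be the sum of the two Fubini–Study forms on $Q$.

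### Admissible manifolds

**Definition 3.1.** An almost complex 4-manifold $(M,J)$ is *admissible* if there are a compact domain $N\subset M$ and $\tau>0$ with the following properties.

* **(A1)** A neighbourhood of $\overline{M\setminus N}$ is identified holomorphically with a neighbourhood of $\{\varphi\ge\tau\}\subset V$, with $\partial N=\{\varphi=\tau\}$. The manifold $M$ is aspherical with $\pi_1M=\Gamma$, and the inclusion of the end induces the standard map $\pi_1Y\to\Gamma$.

  Consequently the universal cover is $\widetilde M=\widetilde N\cup(\mathbb D^2\setminus T)$, where $T=\{\varphi\le\tau\}\subset\mathbb D^2$.

* **(A2)** There is a closed 2-form $\Omega$ on $\widetilde M$ which tames the lift of $J$ and equals $\Omega_0$ outside $\widetilde N$.

**Proposition 3.2.** *Let $W$ be a Stein filling of $(Y,\xi)$. Its complex structure extends to an admissible $J$ on $M=W\cup([0,\infty)\times Y)$. There is an spsh function $\psi$ on $M$ which equals $\varphi$ outside $N$, is constant on $\partial W$, and has no critical points outside $\operatorname{int}W$.*

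*Proof.* **Step 1: a thin tube.** Put $\mathsf m=m\circ p$. On $\{t\le1\}$ we have, uniformly,
$$|\lambda_0|=O(t),\qquad m(z)/\mathsf m=1+O(t),\qquad m(w)/\mathsf m=1+O(t).$$
So both $\Omega_0$ and $d(\mathsf m\lambda_0)$ have the form $\mathsf m(\omega_0+O(t))$.

Fibrewise scaling of $T\mathbb D$ preserves $\mathsf m$. The homotopy formula for this scaling gives a smooth 1-form $\nu$ with
$$\Omega_0=d(\mathsf m\lambda_0+\nu),\qquad |\nu|=O(t^2\mathsf m).$$
Fix a cutoff function $\chi$ equal to $0$ near $(-\infty,2]$ and to $1$ near $[3,\infty)$. On $\{t\le3r\}$,
$$\Omega_1:=d\big(\mathsf m\lambda_0+\chi(t/r)\nu\big)=\mathsf m(\omega_0+O(r)).$$
Fix $r>0$ so small that on $\{t\le 3r\}$ the form $\Omega_1$ tames $J_0$, and also
$$(dd^c\varphi+p^*\vartheta\wedge d^c\varphi)(v,J_0v)>0 \tag{1}$$
for every $v\neq0$ and every covector $\vartheta$ on $\mathbb D$ with $|\vartheta|\le2$.

**Step 2: the almost complex structure.** Form
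$$M=W\cup([0,1]\times Y)\cup\{t\ge r\},$$
where the last piece lies in $V$. The rescaled Liouville flows give collars of $\partial W$ and of $\{t=r\}$ in which each slice is a level of the given spsh function and has complex tangency $\xi$.

On a collar with coordinate $s$, an almost complex structure of this kind is specified by a positive complex structure on $\xi$ and a vector $J\partial_s$ whose $Y$-component is positively transverse to $\xi$. These choices form a contractible space. So the two given complex structures extend to such a $J$ on the middle collar.

Let $\rho$ be a smooth function on $M$ which equals the given spsh function plus a constant on $W$, equals $\varphi$ on $\{t\ge r\}$, and is a function of $s$ with positive derivative in between. Since $\xi$ is a positive contact structure,
$$\mathcal L_\rho(v)>0\quad\text{whenever } v\ne0 \text{ and } |\partial\rho(v)|=0. \tag{2}$$
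Condition (A1) follows from (F1), with $N$ the complement of $\{t>3r\}$.

**Step 3: the form.** Since $\mathbb D$ is contractible, the map $p$ on $\{t\ge r\}$ extends to a smooth equivariant map $p:\widetilde M\to\mathbb D$. Let $M_r$ be the compact part of $M$ bounded by $\{t=r\}$. Consider
$$(dd^c\rho+p^*\vartheta\wedge d^c\rho)(v,Jv)+k_0|\partial\rho(v)|^2, \tag{3}$$
where $v$ is a unit vector over $\widetilde M_r$ for an invariant metric, and $|\vartheta|\le2$.

Modulo $\Gamma$, these pairs $(v,\vartheta)$ form a compact space. Where $|\partial\rho(v)|=0$, the term containing $\vartheta$ vanishes, and (3) is positive by (2). So (3) is positive everywhere once $k_0$ is large.

Choose a function $k(\rho)$ with $k'\ge0$, with $k'=k_0$ on $M_r$, and with $k=0$ on $\{t\ge2r\}$. Define $\psi$ by $d\psi=e^{k(\rho)}d\rho$ and $\psi=\varphi$ on $\{t\ge2r\}$. Then
$$d(\mathsf m\,d^c\psi)=\mathsf m e^{k}\big(dd^c\rho+d\log\mathsf m\wedge d^c\rho+k'\,d\rho\wedge d^c\rho\big).$$
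By (1) and (3), this form tames $J$ up to the level $t=2r$. Continue it by $\Omega_1$ for $2r\le t\le3r$ and by $\Omega_0$ for $t\ge3r$. This proves (A2). Taking $\vartheta=0$ shows that $\psi$ is spsh. ∎

## 4. A pencil of spheres

Throughout this section $(M,J)$ is admissible.

The closure of $T$ in $Q$ is $T\cup K$, where $K=\{(z,\bar z):|z|=1\}$. Define
$$Z=\widetilde N\cup\big(Q\setminus(T\cup K)\big).$$
This is a noncompact manifold without boundary which contains $\widetilde M$. It has a $\Gamma$-invariant almost complex structure $J$, tamed by the extension of $\Omega$ by $\Omega_0$. We use the coordinates $z,w$ outside $\widetilde N$. Define open subsets
$$X^+=Z\setminus\{|z|\ge1\},\qquad X^-=Z\setminus\{|w|\ge1\},$$
$$Z^\circ=\widetilde N\cup\big(\{(z,w)\in\mathbb C^2:|zw|<1\}\setminus T\big).$$
They are connected, and $X^+\cap X^-=\widetilde M\subset Z^\circ$.

The complement of $\mathbb D\times\{\infty\}$ in $X^+$ is homotopy equivalent to $\widetilde M$, which is contractible. The Thom isomorphism therefore gives:

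**(H)** A class in $H_2(X^+)$ is determined by its intersection number with $\{w=\infty\}$. The same holds for $X^-$ and $\{z=\infty\}$.

Put $P=zw$, and let $C_c\subset Q$ be the closure of $\{P=c\}$. These curves form a pencil with base points $q_+=(0,\infty)$ and $q_-=(\infty,0)$. The member $C_1$ contains $K$. The set $C_1\setminus K$ consists of two $G$-invariant discs $\Delta^\pm$, with $q_\pm\in\Delta^\pm\subset X^\pm$.

Since $(1-|z|^2)(1-|w|^2)\le(1-|zw|)^2$, the set $P(T)$ lies in the Stolz region
$$\mathcal S=\{c\in\mathbb D:\ |1-c|\le\kappa(1-|c|)\},\qquad\kappa=e^{\tau/2}.$$
Its closure $\overline{\mathcal S}=\mathcal S\cup\{1\}$ is convex and contains $0$. For $c\in\mathbb P^1\setminus\overline{\mathcal S}$, the curve $C_c$ lies in $Z$ and represents the $\Gamma$-invariant class
$$E=[\{z=\infty\}]+[\{w=\infty\}],\qquad E^2=2,\quad c_1(E)=4,\quad \Omega(E)=2 .$$

### The area lemma

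The *ideal curves* are $\Delta^+$, $\Delta^-$, and the curves $\{z=e\}\setminus K$ and $\{w=e\}\setminus K$ for $|e|=1$. Each is a connected smooth complex curve which is disjoint from $\widetilde N$, closed in $Z$, and noncompact. Each has $\Omega$-area exactly $1$.

A sequence of curves $C_n$ *approaches* an ideal curve $A$ if every point of some nonempty open subset of $A$ is a limit of points $x_n\in C_n$.

**Lemma 4.1.** *Suppose a sequence of embedded $J$-spheres $C_n$ in the class $E$ approaches two distinct ideal curves $A_1,A_2$. Then every accumulation point of the $C_n$ in $Z$ lies on $A_1\cup A_2$.*

*Proof.* Suppose $y\notin A_1\cup A_2$ is an accumulation point. Choose a small closed ball $B$ about $y$, disjoint from $A_1\cup A_2$. By monotonicity, along a subsequence the area of $C_n\cap B$ is at least some $\hbar>0$.

Apply (F3) in the complex manifold $Z\setminus\widetilde N$. The limit curve contains an open subset of each $A_i$, and hence all of it. So the lower limit of the areas of $C_n\setminus B$ is at least $2$. This contradicts $\Omega(E)=2$. ∎

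### The members of the pencil

Let $\mathcal M$ be the set of embedded $J$-spheres in the class $E$ which contain $q_+$ and $q_-$ and meet $Z^\circ$. It contains $C_c$ for $c\in\mathbb D\setminus\mathcal S$. We call these members *standard*.

**Lemma 4.2.** *There is $\delta>0$ with the following property. Let $C\in\mathcal M$ be nonstandard. Then $P$ extends over $q_\pm$ to a holomorphic function $C\setminus\widetilde N\to\mathcal S$. Write $c_\pm(C)$ for its values at $q_\pm$.*

*In the coordinate $\zeta=1/w$, the set $C\cap\{|w|>1\}$ is a graph*
$$z=f(\zeta)=\zeta h(\zeta),\qquad h:\mathbb D\to\mathcal S\ \text{holomorphic},\quad h(0)=c_+(C),$$
*and*
$$\operatorname{dist}(\zeta,f(\zeta))\ \ge\ \delta\operatorname{dist}(0,\zeta)-\log\Big(\kappa+\frac{2\kappa}{|1-c_+(C)|}\Big). \tag{4}$$
*The symmetric statement holds for $C\cap\{|z|>1\}$ and $c_-(C)$.*

*Proof.* For $c\notin\overline{\mathcal S}$, including $c=\infty$, we have $C\cdot C_c=2$. So $C$ meets $C_c$ only at $q_\pm$, and transversally there. Hence $P$ extends holomorphically over $q_\pm$ and takes values in $\overline{\mathcal S}$.

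If $P$ took the value $1$, it would be locally constant there by the maximum principle. Then $C$ would contain $\Delta^+$ or $\Delta^-$, by analytic continuation in $Z\setminus\widetilde N$. This is impossible because $C$ is compact.

Each sphere $\{w=w_0\}$ with $|w_0|>1$ meets $C$ once and transversally. This gives the graph.

For (4), put $H=(1+h)/(1-h)$. Then $\operatorname{Re}H>0$ and
$$|\tan\arg H|=\frac{2|\operatorname{Im}h|}{1-|h|^2}\le2\kappa .$$
So for some $\delta\in(0,1)$ depending only on $\kappa$, the function $H^{1/(1-\delta)}$ has positive real part. The Schwarz–Pick lemma gives
$$|H(\zeta)|\le|H(0)|\,e^{(1-\delta)\operatorname{dist}(0,\zeta)}.$$
Therefore
$$e^{\operatorname{dist}(0,f(\zeta))}\le\frac{2}{1-|h(\zeta)|}\le\kappa\,|H(\zeta)+1|\le\kappa(|H(0)|+1)\,e^{(1-\delta)\operatorname{dist}(0,\zeta)}.$$
The triangle inequality gives (4). ∎

In particular, every member of $\mathcal M$ lies in $Z^\circ\cup\{q_\pm\}$. For standard members put $c_\pm(C_c)=c$.

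**Lemma 4.3 (no escape).** *Let $C_n\in\mathcal M$, and suppose that points $x_n\in C_n$ converge to $x\in Z^\circ$. Then a subsequence of the $C_n$ lies in a compact subset of $Z^\circ\cup\{q_\pm\}$.*

*Proof.* For $\theta<1$, the closure of $\{|zw|\le\theta\}$ in $Q$ misses $K$. If infinitely many $C_n$ are standard, their parameters converge to $P(x)\in\mathbb D$, and the claim follows.

So assume that all $C_n$ are nonstandard, and that $c_\pm(C_n)\to c_\pm\in\overline{\mathcal S}$. We pass to subsequences freely. Let $f_n(\zeta)=\zeta h_n(\zeta)$ be the graph functions of Lemma 4.2. The group $G$ acts diagonally in the coordinates $(z,\zeta)$, so the graph function of $\gamma C_n$ is $\gamma f_n\gamma^{-1}$. We make two observations. Each has a symmetric counterpart for $c_-$.

(a) *If $c_+\ne1$ and $\gamma_n\to\infty$ in $\Gamma$, then a subsequence of $\gamma_nC_n$ approaches an ideal curve $\{z=e\}\setminus K$.*

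Indeed, (4) at $\zeta=\gamma_n^{-1}(0)$ shows that $\gamma_nf_n\gamma_n^{-1}(0)$ leaves every compact subset of $\mathbb D$. By Montel's theorem and the maximum principle, a subsequence of $\gamma_nf_n\gamma_n^{-1}$ converges to a constant $e$ with $|e|=1$.

(b) *If $c_+=1$, then $C_n$ approaches $\Delta^+$. So does $\gamma_nC_n$, for a suitable sequence $\gamma_n\to\infty$ in $\Gamma$.*

Indeed, $h_n\to1$ locally uniformly. So $\gamma f_n\gamma^{-1}\to\mathrm{id}$ for each fixed $\gamma$, and a diagonal argument provides $\gamma_n$.

*Case 1: $c_+=c_-=1$.* The curves approach $\Delta^+$ and $\Delta^-$. They also accumulate at $x$, which lies on neither. This contradicts Lemma 4.1.

*Case 2: exactly one limit equals $1$, say $c_-=1\neq c_+$.* By (a) and (b), for a suitable sequence $\gamma_n$ the curves $\gamma_nC_n$ approach both $\Delta^-$ and some $\{z=e\}\setminus K$. Both ideal curves are disjoint from $X^+$.

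Cap off the disc $\{z=0\}\setminus\operatorname{int}T$ by a singular disc in the contractible manifold $\widetilde M$. This gives a compact cycle in $X^+$ whose intersection number with $E$ is $1$. Every $\gamma_nC_n$ meets this cycle. So these curves accumulate at a point of $X^+$, contradicting Lemma 4.1.

*Case 3: $c_+\ne1$ and $c_-\ne1$.* Suppose that points $y_n\in C_n\cap\widetilde N$ leave every compact set. Since $N$ is compact, there are $\gamma_n\to\infty$ with $\gamma_ny_n\to y\in\widetilde N$. By (a) and its counterpart, the curves $\gamma_nC_n$ approach some $\{z=e\}\setminus K$ and some $\{w=e'\}\setminus K$. This contradicts Lemma 4.1.

Thus Case 3 holds, and the sets $C_n\cap\widetilde N$ lie in one compact set. By the maximum principle, $|P|$ is bounded on $C_n\setminus\widetilde N$ by the larger of $|c_+(C_n)|$ and its supremum over $C_n\cap\partial\widetilde N$. So $|P|\le\theta<1$ there, uniformly in $n$. This proves the lemma. ∎

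### The reducible member

**Proposition 4.4.** *There are embedded $J$-spheres $D^\pm\subset X^\pm$ through $q_\pm$ with*
$$(D^\pm)^2=0,\qquad D^+\cdot D^-=D^+\cdot\{w=\infty\}=D^-\cdot\{z=\infty\}=1 .$$
*The curves $C\setminus\{q_\pm\}$, for $C\in\mathcal M$, are the fibres of a smooth bundle*
$$\pi:\ O=Z^\circ\setminus(D^+\cup D^-)\longrightarrow U$$
*over a connected open set $U\subset\mathbb D$. For compact $A\subset U$, the set $\pi^{-1}(A)\cup\{q_\pm\}$ is compact.*

*Proof.* Blow up $q_\pm$, near which $J$ is integrable. The members of $\mathcal M$ become pairwise disjoint embedded spheres of square zero. Each meets each exceptional curve once and transversally.

By (F2), their union is open and is a smooth sphere bundle over the open set $U=c_+(\mathcal M)$. Removing the two exceptional sections gives a bundle $\pi:O\to U$ with fibre $\mathbb C^*$, where $O$ is an open subset of $Z^\circ$. It has the stated compactness property.

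*We claim that $O\ne Z^\circ$.* Since $U$ is an open subset of the plane, $\pi_2(U)=0$. So the fundamental group of a fibre injects into $\pi_1O$. For a standard fibre, this group is generated by the circle $\{|z|=|w|\}\cap C_c$. That circle lies in $\widetilde M$, so it is contractible in $Z^\circ$. This proves the claim.

Let $x$ be any point of the frontier of $O$ in $Z^\circ$. By Lemma 4.3 and Gromov compactness, there is a stable genus zero curve in the class $E$ which passes through $x,q_+,q_-$ and lies in $Z^\circ\cup\{q_\pm\}$.

Let $D$ be the simple curve underlying a nonconstant component. Its *bidegree* $(D\cdot\{z=\infty\},\,D\cdot\{w=\infty\})$ has nonnegative entries.

Suppose $D$ contains a point with $|z|\ge1$. The function $z$ is not locally constant on $D$ there. Otherwise $D$ would contain a whole curve $\{z=z_0\}\setminus K$, which does not lie in $Z^\circ\cup\{q_\pm\}$. By the open mapping theorem, $D$ then meets a sphere $\{z=z_1\}$ with $|z_1|>1$. So the first entry of the bidegree is positive.

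Thus $D\subset X^+$ if the first entry is zero. Likewise $D\subset X^-$ if the second entry is zero. The entries cannot both vanish, because $\widetilde M$ is contractible and $D$ has positive area.

The bidegrees, counted with multiplicity, add up to $(1,1)$. If there were only one nonconstant component, it would be simple, and embedded by adjunction. It would then belong to $\mathcal M$, contrary to $x\notin O$.

So there are exactly two nonconstant components, both simple: $D^+\subset X^+$ of bidegree $(0,1)$, and $D^-\subset X^-$ of bidegree $(1,0)$. Since $q_\pm\notin X^\mp$, we have $q_\pm\in D^\pm$.

Put $\ell=D^+\cdot D^-$. Connectedness of the stable curve gives $\ell\ge1$. From $D^\pm\cdot E=1$ we get $(D^\pm)^2=1-\ell$. Let $n_\pm\ge0$ be the singularity terms in the two adjunction formulas. Adding these formulas gives
$$4=c_1(E)=2(1-\ell)+4-2(n_++n_-).$$
Hence $\ell=1$ and $n_\pm=0$. So the $D^\pm$ are embedded spheres of square zero.

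By (H) and positivity of intersections, there is only one such sphere through each of $q_\pm$. So the whole frontier of $O$ in $Z^\circ$ lies in $D^+\cup D^-$. A member of $\mathcal M$ meets $D^\pm$ only at $q_\pm$, because $E\cdot D^\pm=1$. Therefore $O$ is open and closed in the connected set $Z^\circ\setminus(D^+\cup D^-)$, and equals it. ∎

## 5. The diffeomorphism and the symplectomorphism

Call an almost complex structure on $\mathbb D^2$, or on $V$, *split* if it preserves the tangent planes to both factors and induces the usual orientation on each. A split structure on $\mathbb D^2$ is tamed by both $\omega_0$ and $\Omega_0$.

### The two rulings

**Proposition 5.1.** *Let $(M,J)$ be admissible. There are smooth submersions $a:X^+\to\mathbb D$ and $b:X^-\to\mathbb D$ whose fibres are $J$-spheres homologous to $D^+$ and $D^-$ respectively. They satisfy $a\gamma=\gamma a$ and $b\gamma=\bar\gamma b$ for $\gamma\in\Gamma$. The map $(a,b):\widetilde M\to\mathbb D^2$ is a diffeomorphism which takes $J$ to a split structure.*

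*Proof.* The sets $T$, $K$, $\Delta^\pm$, the class $E$, and the collection of ideal curves are unchanged if the coordinates $(z,w)$ are replaced by $g(z,w)$ for $g\in G$. Apart from Lemma 4.1, whose statement is therefore unchanged, §4 used $\Omega$ only as a taming form. So Proposition 4.4 holds in each of these coordinate systems.

We obtain, for all $\alpha,\beta\in\mathbb D$, embedded spheres of square zero
$$D^+_\alpha\subset X^+\ \text{ through }(\alpha,1/\alpha),\qquad D^-_\beta\subset X^-\ \text{ through }(1/\beta,\beta).$$
By (H), they are homologous to $D^+$ and $D^-$.

Any $J$-sphere in $X^+$ homologous to $D^+$ meets $\{|w|>1\}$ in the graph of a holomorphic map $\zeta\mapsto z$ from $\mathbb D$ into a compact subset of $\mathbb D$. Such a map has exactly one fixed point, and its derivative there has modulus less than $1$. So the sphere meets $\Delta^+$ once and transversally. By positivity of intersections, it is one of the $D^+_\alpha$.

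In particular, the $D_\alpha^+$ are pairwise disjoint, and $\gamma D^+_\alpha=D^+_{\gamma\alpha}$. By (F2), their union is open and is a smooth sphere bundle over $\mathbb D$.

The group $\Gamma$ acts properly on $X^+$, since it acts properly on $\widetilde N$ and on $\mathbb D\times\mathbb P^1$. The union of the $D^+_\alpha$ is the $\Gamma$-orbit of a compact set, so it is also closed. Hence it is all of $X^+$.

Define $a=\alpha$ on $D_\alpha^+$. The isomorphism $TX^+/\ker da\to\mathbb C$ preserves orientation along $\Delta^+$, and hence everywhere. Define $b$ in the same way.

Each $D^+_\alpha$ meets each $D^-_\beta$ exactly once and transversally, at a point of $X^+\cap X^-=\widetilde M$. This proves the last assertion. ∎

### Straightening the rulings at infinity

The hypersurface $F=(\mathbb D\times S^1)/\Gamma\subset X^+/\Gamma$ is compact. Write $d_z$ and $d_w$ for the real differentials in the two factors.

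**Lemma 5.2.** *On an invariant neighbourhood of $\mathbb D\times S^1$ there is a smooth equivariant homotopy $a_s$ of maps to $\mathbb D$, with $a_0=a$, $a_1=z$, and $\det d_za_s>0$.*

*Proof.* For $|w|=1$, the complex curve $\mathbb D\times\{w\}$ is properly isotopic in $X^+$ to $\mathbb D\times\{\infty\}$. So it meets each $D^+_\alpha$ once and transversally. Hence $h_w=a(\cdot,w)$ is an orientation-preserving diffeomorphism of $\mathbb D$, and $h_{\bar\gamma w}=\gamma h_w\gamma^{-1}$.

By compactness of $F$, the maps $h_w$ are uniformly quasiconformal and move points a bounded hyperbolic distance. So they extend by the identity to the circle.

We use the isotopy of Earle and McMullen [EM]. Let $\mu_w$ be the Beltrami coefficient of $h_w$. Let $g_{w,s}$ be a quasiconformal self-map of $\mathbb D$ with coefficient $(1-s)\mu_w$, and set
$$h_{w,s}=\operatorname{ex}(g_{w,s}|_{S^1})^{-1}\circ g_{w,s}.$$
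By (F4), this diffeomorphism is independent of the normalization of $g_{w,s}$, and it depends continuously on $(w,s)$ in $C^\infty_{\rm loc}$. It satisfies
$$h_{w,0}=h_w,\qquad h_{w,1}=\mathrm{id},\qquad h_{\bar\gamma w,s}=\gamma h_{w,s}\gamma^{-1}.$$

We obtain a homotopy $F\times[0,1]\to\Sigma$ whose differential $d_z$ is continuous and has positive determinant. Make the homotopy constant near $s=0,1$. Smooth it relative to its ends, by mollifying in the charts $(z,w,s)$ and using a partition of unity. This approximates both the map and $d_z$ uniformly, so it preserves the positivity.

Extend the result to a neighbourhood of $F$, with end maps $a$ and $z$. Shrink the neighbourhood so that positivity persists, and lift. ∎

Let $b_s$ be the analogous homotopy from $b$ to $w$ near $S^1\times\mathbb D$. From now on, $(M,J,\psi)$ is given by Proposition 3.2.

**Proposition 5.3.** *There are a diffeomorphism $\Psi:M\to V$ and an almost complex structure $J'$ on $M$ such that:*

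* *$\Psi$ is the identity outside a compact set, and $\Psi_*J'$ is split;*
* *$J'$ is joined to $J$ by a compactly supported path of structures, each of which is tamed by $dd^c_J\psi$ and makes $\psi$ spsh.*

*Proof.* Fix a cutoff function $\chi$ with values in $[0,1]$, equal to $0$ near $(-\infty,1]$ and to $1$ near $[2,\infty)$. For large $R$ put
$$a'=a_{\chi(\varphi/R)},\qquad b'=b_{\chi(\varphi/R)}$$
on $\{\varphi\ge R\}$, and put $(a',b')=(a,b)$ on the rest of $\widetilde M$.

To check that $a'$ is defined and to estimate it, use $\Gamma$ to move $z$ into a fixed compact set. There $\varphi\ge R$ implies $1-|w|=O(e^{-R})$. The maps $a_s$ are smooth across $|w|=1$. So, in the hyperbolic metrics, their covariant derivatives of orders one and two are bounded, and those involving a $w$-direction are $O(e^{-R})$. The first two derivatives of $\chi(\varphi/R)$ are $O(1/R)$.

It follows that on the shell $\{R\le\varphi\le2R\}$:

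* $d_za'$ and its inverse are bounded in $C^1$, independently of $R$, and $\det d_za'>0$;
* $d_wa'=O(1/R)$ in $C^1$.

The symmetric statements hold for $b'$. Hence $(a',b')$ is a local diffeomorphism for large $R$. It descends to a local diffeomorphism $\Psi:M\to V$ which is the identity on $\{\varphi\ge2R\}$. Being proper, $\Psi$ is a covering. It induces an isomorphism on $\pi_1$, so it is a diffeomorphism.

On the shell, $\ker da'$ and $\ker db'$ are graphs of linear maps over the $w$-direction and the $z$-direction respectively. These linear maps are $O(1/R)$ in $C^1$. Define $J'$ there by requiring that it preserve both kernels, and that
$$dw:\ker da'\to\mathbb C,\qquad dz:\ker db'\to\mathbb C$$
be complex linear. Near the boundary of the shell both kernels are $J$-invariant, so $J'=J$ there. Put $J'=J$ off the shell. Then $\Psi_*J'$ is split.

Scaling the two linear maps by a factor in $[0,1]$ gives a path from $J$ to $J'$. It is supported in the shell and is $O(1/R)$-close to $J$ in $C^1$. On the shell, $\psi=\varphi$ has bounded gradient and Hessian, and $dd^c_J\psi=\omega_0$ is the Kähler form of the metric. This gives the last assertion for large $R$. ∎

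**Proof of Theorem A(1) and (2).** A large sublevel set of $\psi$ is $W$ with a product collar attached. The map $\Psi$ takes it to a disk bundle in $V=T^*\Sigma$ and is the identity near the boundary. Absorbing the collar proves (1).

The forms $dd^c_J\psi$ and $\Psi^*\omega_0$ both tame $J'$. So
$$(1-s)\,d^c_J\psi+s\,\Psi^*\lambda_0,\qquad 0\le s\le1,$$
is a path of Liouville forms which is constant outside a compact set. By Moser's argument, $(M,d_J^c\psi)$ is exact symplectomorphic to $T^*\Sigma$.

The Liouville field of $d_J^c\psi$ is complete, and $\psi$ has no critical points outside $\operatorname{int}W$. So $(M,d_J^c\psi)$ is the completion of $(W,d_J^c\psi)$. On $W$, linear interpolation joins $\psi$ to the original spsh function, and this does not change the completion up to exact symplectomorphism. This proves (2). ∎

## 6. The Stein homotopy

**Proposition 6.1.** *Let $J$ be a split structure on $V$ which equals $J_0$ outside a compact set. Then for every compact subset of $V$ there is a smooth function on $V$ which is spsh for $J$ along that subset.*

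*Proof.* Take $N=\{\varphi\le\tau\}$ with $\tau$ so large that the interior of $N$ contains both the given set and the support of $J-J_0$. Then $(V,J)$ is admissible with $\Omega=\Omega_0$, so §4 applies.

Suppose that no function is spsh along $N$. We use a duality argument in the manner of Sullivan [Su]. By the Hahn–Banach theorem, there is a probability measure $\mu$ on the unit tangent bundle over $N$ with
$$\int\mathcal L_u\,d\mu=0\qquad\text{for all }u\in C^\infty(V).$$
Project the support of $\mu$ to $N$, and let $\Lambda\subset T=\widetilde N$ be the preimage of this set. Then $\Lambda$ is closed in $Z$, nonempty and $\Gamma$-invariant. In particular it is noncompact. It satisfies the following maximum principle.

$(*)$ *If $u$ is smooth near $x\in\Lambda$ and $u|_\Lambda$ has a local maximum at $x$, then there is a unit vector $v$ at $x$ with $|\partial u(v)|=0$ and $\mathcal L_u(v)\le0$.*

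Suppose not. Then $e^{ku}$ is spsh near $x$ for large $k$. Subtracting a small multiple of the squared distance to $x$ gives an spsh function $u_1$ on a small closed ball $B$ which embeds in $V$, such that $u_1|_{\Lambda\cap B}$ has a strict maximum at $x$.

Choose a convex nondecreasing function $\chi$ such that $\chi(u_1)$ vanishes near $\Lambda\cap\partial B$ and $\chi'(u_1(x))>0$. There is a smooth function on $V$ which, near the image of $\Lambda$, equals $\chi(u_1)$ in $B$ and zero outside $B$. Its Levi form has positive integral against $\mu$. This contradiction proves $(*)$.

Now let $\pi:O\to U$ be the bundle of Proposition 4.4, and put $A=\pi(\Lambda\cap O)$. This set has three properties.

* It is closed in $U$, by the compactness property of $\pi$ and because $q_\pm\notin\Lambda$.
* It is nonempty, because $D^+\cup D^-$ is compact and $\Lambda$ is not.
* It is not all of $U$, because the standard fibres miss $T$.

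Since $U$ is connected, we can choose $c_*\in U\setminus A$ which has a unique nearest point $c_1$ in $A$. The function $u_0=-|\pi-c_*|^2$ attains its maximum over $\Lambda\cap O$ exactly on the compact set $\Lambda_1=\Lambda\cap\pi^{-1}(c_1)$.

Fix a compact neighbourhood $B_1\subset O$ of $\Lambda_1$ on which $du_0\ne0$. There the vectors with $|\partial u_0(v)|=0$ are exactly the tangents to the fibres. The form $\mathcal L_{u_0}$ vanishes on them, because $u_0$ is constant on these holomorphic curves. So there is a constant $L$ with
$$|\mathcal L_{u_0}(v)|\le L\,|\partial u_0(v)|\qquad\text{for all unit vectors }v\text{ over }B_1. \tag{5}$$

Let $\eta$ be a holomorphic coordinate on $\pi^{-1}(c_1)\cong\mathbb C^*$. Let $g$ be a smooth function on $O$ which restricts to $e^{k\operatorname{Re}\eta}$ on this fibre. For $v$ tangent to the fibre,
$$\mathcal L_g(v)=k^2g\,|d\eta(v)|^2,\qquad |\partial g(v)|=kg\,|d\eta(v)|.$$
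Fix $k$ so large that
$$\mathcal L_g(v)>L\,|\partial g(v)|\qquad\text{for all unit vectors }v\text{ tangent to the fibre along }\Lambda_1. \tag{6}$$

For small $\varepsilon>0$, the function $u_0+\varepsilon g$ attains its maximum over $\Lambda\cap B_1$ at a point $x_\varepsilon$ in the interior of $B_1$, and $x_\varepsilon$ tends to $\Lambda_1$ as $\varepsilon\to0$. Let $v_\varepsilon$ be the vector at $x_\varepsilon$ given by $(*)$. Then $|\partial u_0(v_\varepsilon)|=\varepsilon|\partial g(v_\varepsilon)|$. By (5),
$$\varepsilon\mathcal L_g(v_\varepsilon)\le-\mathcal L_{u_0}(v_\varepsilon)\le\varepsilon L\,|\partial g(v_\varepsilon)| .$$
Any limit of the $v_\varepsilon$ is a unit vector tangent to the fibre along $\Lambda_1$, and it violates (6). ∎

**Proof of Theorem A(3).** Put $J_1=\Psi_*J'$. The positive complex structures on an oriented plane form a contractible space. So there is a smooth path $J_s$ of split structures from $J_0$ to $J_1$, all equal to $J_0$ on $\{\varphi\ge R_0\}$ for some $R_0$.

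Being spsh along a compact set is an open condition on $J$ and a convex condition on the function. So Proposition 6.1 and a partition of unity in $s$ give a smooth family of functions $u_s$, supported in one compact set, with $u_s$ spsh for $J_s$ along $\{\varphi\le R_0+1\}$.

Choose a convex function $\chi$ which vanishes on $(-\infty,R_0]$ and has derivative $1$ on $[R_0+1,\infty)$. For small $\varepsilon>0$, the functions
$$\psi_s=\chi(\varphi)+\varepsilon u_s$$
are spsh for $J_s$ on all of $V$. They equal $\varphi$ plus a constant outside a fixed compact set. Linear interpolation joins $\psi_0$ to $\varphi$, and joins $\psi_1$ to $\psi\circ\Psi^{-1}$.

Together with Proposition 5.3, this joins $(J,\psi)$ to $\Psi^*(J_0,\varphi)$ through almost complex structures with spsh functions. Up to additive constants, the path is fixed outside a compact set. Restrict it to a large sublevel set. That set deforms to $W$ through regular sublevel sets of $\psi$.

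So $W$ and $D^*\Sigma$ are Weinstein deformation equivalent. By (F5), they are Stein deformation equivalent. ∎

## 7. Nonorientable surfaces

Now let $\Sigma=\mathbb D/\Gamma$ be nonorientable, and let $\Gamma^+\subset\Gamma$ be the orientation-preserving subgroup. An orientation-reversing isometry $g$ acts holomorphically on $Q$ by
$$g(z,w)=\big(g(\bar w),\overline{g(z)}\big).$$
This action preserves $\varphi$ and corresponds to the natural action on $T\mathbb D$. So again $V=\mathbb D^2/\Gamma\cong T^*\Sigma$. Split structures on $V$ are those whose lifts to $\mathbb D^2$ are split.

Section 3 applies without change, using the nonorientable case of (F1). Apply §4 and Proposition 5.1 to $\Gamma^+$.

An element of $\Gamma\setminus\Gamma^+$ exchanges $X^+$ with $X^-$, and $\Delta^+$ with $\Delta^-$. By the uniqueness of the spheres in Proposition 5.1, it exchanges the two rulings. Hence $(a,b)$ is $\Gamma$-equivariant.

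Construct $a_s$ for $\Gamma^+$ as in Lemma 5.2, and define $b_s$ by
$$\overline{b_s(x)}=g^{-1}\big(a_s(gx)\big),\qquad g\in\Gamma\setminus\Gamma^+ .$$
This is independent of $g$. With this choice, $(a',b')$ is $\Gamma$-equivariant and the path from $J$ to $J'$ is $\Gamma$-invariant. The rest of §5 and all of §6 are unchanged. This completes the proof of Theorem A.

**Proof of Corollary B.** For nonorientable $\Sigma$, the contact manifold $(S^*\Sigma,\xi)$ is planar; see [LO, §2]. By the theorem of Niederkrüger and Wendl [NW], every minimal weak filling of a planar contact manifold is symplectic deformation equivalent to a Stein filling. Now apply Theorem A. ∎
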